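\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Hs}{\mathcal H^s}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\capa}{\operatorname{cap}}\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\gen}{gen}

\title[Sharp thresholds for dimension drop]{Sharp thresholds for dimension drop of harmonic measure on Ahlfors regular subsets of quasicircles and Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
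Let $0<s<1$. We prove that harmonic measure has dimension less than $s$ on every $s$-Ahlfors regular subset of every $K$-quasicircle if and only if $s\ge(K+K^{-1})^2/8$. For $L$-bi-Lipschitz curves the condition is $s\ge(L^2+L^{-2}-1)/2$. For $M$-Lipschitz graphs we identify the threshold as the value of an extremal length problem and show that it lies strictly between $1/2$ and $1$. Below each threshold we construct sets whose harmonic measure is comparable to $\mathcal H^s$. In $\mathbb R^{n+1}$, the threshold for graphs of small slope $M$ exceeds $n-1/2$ by an amount comparable to $M^2$. Hence Tolsa's dimension drop theorem for subsets of $C^1$ hypersurfaces fails for Lipschitz graphs, however small their slope.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E\subset\R^{n+1}$, $n\ge1$, be a nonpolar compact set whose complement is connected and Wiener regular. We write $\omega=\omega_E$ for harmonic measure of the complement with pole at infinity, normalized to have mass one. This is the equilibrium measure of $E$, and moving the pole to a finite point changes it by a factor bounded above and below. The associated Green function is denoted by $G=G_E$. In the plane,
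\[
 G(z)=\int\log|z-w|\,d\omega(w)-\log\capa E,
\]
while for $n\ge2$ the function $1-G$ is the capacitary potential of $E$.

The dimension $\dim\omega$ is the least Hausdorff dimension of a Borel set carrying $\omega$, and one speaks of \emph{dimension drop} when $\dim\omega<\dim E$. Planar harmonic measure has dimension at most one, by the theorem of Jones and Wolff~\cite{JW}. The analogous bound is false in space~\cite{Wol}, although $\dim\omega$ stays away from the ambient dimension~\cite{Bou}. Dimension drop for self-similar Cantor sets goes back to Carleson~\cite{Car}; see also Batakis~\cite{Bat}.

Much of the recent work replaces self-similarity by Ahlfors regularity. We call a compact set $E$ with more than one point \emph{$s$-regular} if
\[
 \Hs(E\cap B(x,r))\approx r^s,\qquad x\in E,\quad 0<r\le\diam E.
\]
Azzam~\cite{Az} proved dimension drop for $s>n$, and also for uniformly non-flat sets with $s$ close to $n$. The second result was quantified by Pathak~\cite{Pa} and by Cai and Tolsa~\cite{CT}, in ranges of $s$ that depend on the constants of the set. Tolsa~\cite{T} found a range that does not: the dimension drops whenever $n-\frac12\le s<n$ and $E$ lies in a hyperplane or, more generally, in a $C^1$ hypersurface.

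In the other direction, David, Jeznach and Julia~\cite{DJJ} disproved a conjecture of Volberg~\cite{Vol} by constructing planar $s$-regular sets of small dimension with $\omega\approx\Hs|_E$. They also report an earlier unpublished example of Bishop, which is not Ahlfors regular. Cai, Jeznach and Tolsa obtained such sets on a line for all $s<1/2$~\cite{CJTa}, and in the plane for all $s<1$~\cite{CJTb}.

Thus the planar threshold is $1/2$ on $C^1$ curves and $1$ for arbitrary sets. These results leave open what happens on rough curves, beginning with Lipschitz graphs. We answer this question for three classes of curves. A \emph{$K$-quasicircle} is the image of $\R$ under a $K$-quasiconformal homeomorphism of $\C$; by M\"obius invariance, using the unit circle instead of $\R$ would not affect our statements. An \emph{$L$-bi-Lipschitz curve} is the image of $\R$ under a map $f:\C\to\C$ with $L^{-1}|z-w|\le|f(z)-f(w)|\le L|z-w|$.

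\begin{theorem}\label{thm:qc}
Let $K,L\ge1$ and $0<s<1$.
\begin{enumerate}
\item[(a)] If
\[
 s\ge\frac{(K+K^{-1})^2}{8},
\]
then $\dim\omega_E<s$ for every $s$-regular subset $E$ of a $K$-quasicircle. Otherwise, some $K$-quasicircle contains an $s$-regular set $E$ with $\omega_E\approx\Hs|_E$.
\item[(b)] The same alternative holds for $L$-bi-Lipschitz curves, with the condition
\[
 s\ge\frac{L^2+L^{-2}-1}{2}.
\]
\end{enumerate}
\end{theorem}

Both thresholds equal $1/2$ for a line. They reach $1$ at $K=1+\sqrt2$ and at $L=(1+\sqrt5)/2$, so these fixed amounts of distortion already allow examples in every dimension below one. No fixed slope has this property.

\begin{theorem}\label{thm:graph}
For each $M>0$ there is a number $\sigma(M)\in(1/2,1)$ with the following property. If $\sigma(M)\le s<1$, then $\dim\omega_E<s$ for every $s$-regular subset $E$ of an $M$-Lipschitz graph in the plane. If $0<s<\sigma(M)$, some $M$-Lipschitz graph contains an $s$-regular set $E$ with $\omega_E\approx\Hs|_E$. Moreover,
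\begin{equation}\label{eq:sigma}
 \max\left\{\frac12+\frac{(\arctan M)^2}{80},\ \frac{M}{M+8}\right\}
 \le\sigma(M)\le
 \min\left\{\frac{1+M^2}{2},\ \frac{\pi}{2(\pi-\arctan M)}\right\}.
\end{equation}
\end{theorem}

The number $\sigma(M)$ is defined by the extremal problem \eqref{eq:beta}. We have no closed formula for it, but \eqref{eq:sigma} shows that $\sigma(M)-\frac12\approx M^2$ for small $M$ and $1-\sigma(M)\approx1/M$ for large $M$. In higher dimensions we do not determine the exact threshold, but we obtain the same quadratic behavior.

\begin{theorem}\label{thm:higher}
Let $n\ge2$ and $M>0$.
\begin{enumerate}
\item[(a)] If $n-1<s<n-1+\sigma(M)$, some $M$-Lipschitz graph in $\R^{n+1}$ contains an $s$-regular set $E$ with $\omega_E\approx\Hs|_E$.
\item[(b)] There is $\varepsilon(n,M)>0$ such that $\dim\omega_E<s$ for every $s$-regular subset $E$ of an $M$-Lipschitz graph in $\R^{n+1}$ whenever
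\[
 \min\left\{n-\frac12+\frac n2M^2,\ n-\varepsilon(n,M)\right\}<s<n.
\]
\end{enumerate}
\end{theorem}

\subsection*{Idea of the proof}
The thresholds measure how fast harmonic measure can decay at the tip of a slit. The decay exponent is $1/2$ for a straight slit, and it increases when the slit winds or oscillates.

To prove dimension drop we follow Tolsa~\cite{T}. At the end of a gap of $E$ we compare $E$ with the slit containing it, and we use the smaller gaps to reach the critical value of $s$. A length--area estimate gives the largest exponent of a quasiconformal or bi-Lipschitz slit. The extremal slits are logarithmic spirals, whose role in rotation problems is well known~\cite{GuM,AIPS}. See also Prause~\cite{Pr} for the scaling and twisting of conformal maps with quasiconformal extensions.

For the examples we take from~\cite{CJTa,CJTb} the idea of giving each parent a large number of children, spread along a reference curve. In those papers the curve is a segment or a circle, and the potential is corrected using exact identities for Chebyshev nodes or roots of unity. Our reference arcs have no such identities. We only adjust sizes, as in~\cite{DJJ}, but we do not prescribe the masses in advance. Instead, a fixed point argument makes the harmonic measure of each cylinder equal to the $s$-th power of its size. This works whenever the Green function of the arc is H\"older continuous with exponent larger than $s$.

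\subsection*{Organization of the paper}
Section~\ref{sec:construction} gives the construction for a general reference arc. Section~\ref{sec:tip} introduces the tip exponent and proves dimension drop at and above it. Sections~\ref{sec:spiral} and~\ref{sec:graph} treat the three classes of curves, and Section~\ref{sec:higher} deals with higher dimensions. The three theorems are deduced in the last subsection.

\subsection*{AI Disclosure}
This paper was written by a large language model. Its proofs have not been independently refereed.

\section{The $N$-adic construction along a reference arc}
\label{sec:construction}

We use standard facts on potentials, extremal length and quasiconformal maps, for which see~\cite{Ran,GM,AIM}. In particular, a $K$-quasiconformal map $f$ of $\C$ is quasisymmetric:
\begin{equation}\label{eq:qs}
 \frac{|f(a)-f(b)|}{|f(a)-f(c)|}\le C_K\max(t^K,t^{1/K}),\qquad t=\frac{|a-b|}{|a-c|}.
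\end{equation}
Consequently, if $u$ is positive and harmonic in $f(B(z,r))$, then $u\circ f$ satisfies Harnack's inequality on $B(z,r/2)$ with a constant depending only on $K$.

\subsection{Parameters and construction}
Put $I=[-1/2,1/2]$ and let $0<\alpha\le1$. An \emph{$\alpha$-arc} is a set $\Gamma=\phi(I)\subset B(0,1)$, where $\phi$ is a quasiconformal map of $\C$, such that
\begin{equation}\label{eq:holder}
 G_\Gamma(z)\le C\dist(z,\Gamma)^\alpha,\qquad z\in\C.
\end{equation}
Fix such an arc, a dimension $0<s<\alpha$, and exponents $1<p<\alpha/s$ and $q>p$. The value of $q$ will be specified in Lemma~\ref{lem:children}. Finally, let $\delta>0$ be small in terms of these data. Constants are independent of $\delta$ until Section~\ref{subsec:fixed}.

Among the points of $\Gamma$ at distance at least $\delta$ from both endpoints, choose a maximal $\delta$-separated set of \emph{nodes} $z_j=\phi(t_j)$, $1\le j\le N$. Every point of $\Gamma$ is within $3\delta$ of a node, so $N\gtrsim1/\delta$.

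Let $Q$ range over finite words in $\{1,\dots,N\}$, and let $\gen(Q)$ be the length of $Q$. A family of ratios $\lambda=(\lambda_{Qj})$ is \emph{admissible} if
\[
 \delta^q\le\lambda_{Qj}\le\delta^p\qquad\text{for all }Q,j.
\]
Set $x_\varnothing=0$, $r_\varnothing=1$, and
\begin{equation}\label{eq:children}
 x_{Qj}=x_Q+r_Qz_j,\qquad r_{Qj}=\lambda_{Qj}r_Q.
\end{equation}
The points $x_Q$ converge along each infinite word. Let $E=E(\lambda)$ be the compact set of all limits, and let the cylinder $E_Q$ consist of the limits along words beginning with $Q$. Our goal in this section is the following.

\begin{proposition}\label{prop:construction}
For a suitable $q$ and every sufficiently small $\delta$, there is an admissible $\lambda$ such that $\omega(E_Q)=r_Q^s$ for all $Q$. The set $E=E(\lambda)$ is then $s$-regular, and $\omega\approx\Hs|_E$.
\end{proposition}

\subsection{Geometry and capacity}

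\begin{lemma}\label{lem:geometry}
For every admissible $\lambda$ and all $Q,j$,
\[
 E_Q\subset B(x_Q,2r_Q),\qquad
 \dist(x_{Qj},E\setminus E_{Qj})\ge\tfrac34\delta r_Q,\qquad
 \capa E_Q\ge\delta^2r_Q.
\]
\end{lemma}

\begin{proof}
The inclusion follows by summing the displacements in \eqref{eq:children}. It shows that the siblings of $E_{Qj}$ are at distance at least $(\delta-2\delta^p)r_Q$ from $x_{Qj}$. By induction on the generation, $E\setminus E_Q$ is at distance at least $(\frac34\delta^{1-p}-1)r_Q$ from $x_{Qj}$. This proves the second assertion, and also
\begin{equation}\label{eq:sep}
 \dist(E_{Qj},E\setminus E_{Qj})\ge\tfrac12\delta r_Q\ge r_{Qj}.
\end{equation}

Choose two independent points of $E_Q$ according to the uniform Bernoulli measure. If their words share exactly $k$ letters after $Q$ before they first differ, their distance is at least $\frac12\delta^{1+qk}r_Q$. The expectation of $k$ is $1/(N-1)$. Thus the logarithmic energy of this measure is at most
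\[
 \log\frac{2}{\delta r_Q}+\frac{q\,|\log\delta|}{N-1}\le\log\frac1{\delta^2r_Q}.\qedhere
\]
\end{proof}

By the lemma and Wiener's criterion, $G=G_E$ is continuous and vanishes on $E$. Denote its mean over $\partial B(x,R)$ by $m(x,R)$.

\begin{lemma}\label{lem:means}
For $x\in\C$, $R>0$, and every nonpolar compact set $F\subset E\cap B(x,R/2)$,
\begin{align}
 \omega(B(x,R))\log2&\le m(x,2R)-G(x),\label{eq:jensen}\\
 m(x,R)&\le3\,\omega(B(x,R))\log\frac{2R}{\capa F}.\label{eq:capacity}
\end{align}
The first inequality does not require the existence of $F$.
\end{lemma}

\begin{proof}
The first inequality follows from Jensen's formula. For the second, write $G=h-\int_Bg_B(\cdot,w)\,d\omega(w)$ in $B=B(x,R)$, where $h$ is the harmonic extension of $G|_{\partial B}$ and $g_B(z,w)\le\log(2R/|z-w|)$ is the Green function of $B$. On $F$ we have $G=0$ and, by Harnack's inequality, $h\ge m(x,R)/3$. Integrate against the equilibrium measure of $F$ and use Frostman's theorem.
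\end{proof}

\subsection{The harmonic measure of the children}

\begin{lemma}\label{lem:children}
There is $q>p$ such that, for all small $\delta$ and all admissible $\lambda$,
\[
 \delta^{qs}\le\frac{\omega(E_{Qj})}{\omega(E_Q)}\le\delta^{ps}\qquad\text{for all }Q,j.
\]
\end{lemma}

\begin{proof}
After a similarity we may assume that $x_Q=0$ and $r_Q=1$. Then $E\setminus E_Q$ lies outside $B(0,\frac34\delta^{1-p})$, while
\[
 E_{Qj}\subset B(z_j,2\delta^p),\qquad \capa E_{Qj}\ge\delta^{q+2}.
\]

\smallskip
\noindent\emph{Step 1: the parent.}
Put $m=m(0,4)$. Harnack's inequality gives $G\approx m$ on $|z|=4$, and Lemmas~\ref{lem:geometry} and~\ref{lem:means} give
\begin{equation}\label{eq:parent}
 \omega(E_Q)\lesssim m\lesssim|\log\delta|\,\omega(E_Q).
\end{equation}

\smallskip
\noindent\emph{Step 2: the upper bound.}
Let $\xi$ be a point where $G|_\Gamma$ attains its maximum. Since $G_\Gamma\ge\log4$ on $|z|=4$, the maximum principle in $B(0,4)\setminus\Gamma$ and \eqref{eq:holder} yield
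\begin{equation}\label{eq:compare}
 G(z)\le G(\xi)+Cm\dist(z,\Gamma)^\alpha,\qquad |z|\le4.
\end{equation}
By \eqref{eq:jensen}, this implies $\omega(B(\xi,8\delta))\lesssim m\delta^\alpha$. The disk $B(\xi,4\delta)$ contains a child of $E_Q$, so \eqref{eq:capacity} gives
\[
 G(\xi)\le m(\xi,8\delta)\lesssim q\,m\,\delta^\alpha|\log\delta|.
\]
Insert this in \eqref{eq:compare} and apply \eqref{eq:jensen} to $B(z_j,\delta)$. Together with \eqref{eq:parent}, we get
\[
 \omega(E_{Qj})\le Cq\,\delta^\alpha|\log\delta|^2\,\omega(E_Q).
\]
The upper bound follows because $ps<\alpha$.

\smallskip
\noindent\emph{Step 3: the lower bound.}
Consider the path $w(y)=\phi(t_j+iy)$, $y\ge0$. Let $y_0$ be the first time at which $|w|=4$, and $y_1$ the first time at which $|w-z_j|=\delta/4$. By \eqref{eq:qs}, $\log(y_0/y_1)\lesssim|\log\delta|$. For $y_1\le y\le y_0$, quasisymmetry also shows that $\phi(B(t_j+iy,y/2))$ lies in a fixed bounded set and has distance at least $c\delta$ from $\Gamma$. For small $\delta$ it therefore misses $E$.

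Applying Harnack's inequality $O(|\log\delta|)$ times along the path, and then on $\partial B(z_j,\delta/4)$, we obtain
\[
 m(z_j,\delta/4)\ge\delta^Am,
\]
where $A$ depends only on $\phi$. Since $E\cap B(z_j,\delta/4)=E_{Qj}$, inequalities \eqref{eq:capacity} and \eqref{eq:parent} give
\[
 \omega(E_{Qj})\ge\frac{c\,\delta^A}{q\,|\log\delta|}\,\omega(E_Q).
\]
Any $q>\max(p,A/s)$ has the required property.
\end{proof}

\subsection{Choice of the ratios}\label{subsec:fixed}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Fix $q$ and $\delta$ as in Lemma~\ref{lem:children}. In the product topology, the admissible families form a compact convex metrizable set. That lemma says that this set is mapped into itself by
\[
 \Phi(\lambda)_{Qj}=\left(\frac{\omega(E_{Qj})}{\omega(E_Q)}\right)^{1/s},\qquad E=E(\lambda).
\]

We check that $\Phi$ is continuous. For $x\in E$ and $0<r\le1$, let $Q$ be the longest word with $x\in E_Q$ and $r_Q\ge r$. By \eqref{eq:sep},
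\begin{equation}\label{eq:ball}
 E\cap B(x,r)\subset E_Q,\qquad \delta^{q\gen(Q)}\le r_Q\le\delta^{-q}r.
\end{equation}
Hence $\omega(B(x,r))\le\delta^{ps\gen(Q)}\le C_\delta r^{ps/q}$, uniformly in $\lambda$.

Now let $\lambda^k\to\lambda$. Each cylinder of $E(\lambda^k)$ converges in the Hausdorff distance to the corresponding cylinder of $E(\lambda)$. If a subsequence of the equilibrium measures converges weakly to $\nu$, the uniform growth bound implies that their potentials converge locally uniformly. Thus $\nu$ is a probability measure on $E(\lambda)$ whose potential is finite and constant there, and so $\nu=\omega_{E(\lambda)}$. By \eqref{eq:sep}, the masses of the cylinders converge. This proves continuity.

The Schauder--Tychonoff theorem provides a fixed point of $\Phi$. Multiplying the ratios along a word gives $\omega(E_Q)=r_Q^s$. By \eqref{eq:ball}, $\omega(B(x,r))\le\delta^{-qs}r^s$. Conversely, the shortest word $P$ with $x\in E_P$ and $4r_P\le r$ satisfies $E_P\subset B(x,r)$ and $r_P\ge\delta^qr/4$. Therefore $\omega(B(x,r))\approx r^s$, which implies that $\omega\approx\Hs|_E$ and that $E$ is $s$-regular.
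\end{proof}

\section{The tip exponent and dimension drop}
\label{sec:tip}

\subsection{Two known estimates}
Let $E\subset\R^{n+1}$ be $s$-regular, with $n-1<s<n$. Its complement is a uniform domain~\cite[Section~2]{DFM} and satisfies the capacity density condition~\cite[Section~2]{T}. We shall use the standard comparison between harmonic measure and the Green function in such domains; see~\cite[Section~3]{AH}.

\begin{lemma}\label{lem:corkscrew}
Let $\Lambda\ge1$, $x\in E$ and $0<r\le\diam E$. If $|z-x|\le\Lambda r$ and $\dist(z,E)\ge r/\Lambda$, then
\[
 \omega(B(x,r))\approx r^{n-1}G(z),
\]
with constants depending only on $E$ and $\Lambda$. In particular, $\omega$ is doubling.
\end{lemma}

\begin{lemma}\label{lem:criterion}
Suppose that there are $s'<s$ and $c>0$ such that, for all $x\in E$ and $0<r\le\diam E$, some $y\in E\cap B(x,r)$ satisfies
\[
 \omega(B(y,\rho))\ge c\,(\rho/r)^{s'}\omega(B(x,r)),\qquad 0<\rho\le cr.
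\]
Then $\dim\omega<s$.
\end{lemma}

This follows from a criterion of Bourgain, Batakis and Azzam, stated in~\cite[Section~2.4]{T} and proved in~\cite[Section~5]{Az}. It provides a constant $A$, depending only on $n$, $s$ and the regularity constant of $E$, with the following property. If, for some $c_1>0$, every ball $B(x,r)$ as above contains a point $y\in E$ with $\rho^{-s}\omega(B(y,\rho))\ge Ar^{-s}\omega(B(x,r))$ for some $\rho\in[c_1r,r]$, then $\dim\omega<s$. To obtain the lemma, take $\rho=c_1r$ with $c_1$ small.

\subsection{Rays and extremal length}
Let $\mathcal Q_K$ be the family of $K$-quasiconformal maps of $\C$, let $\mathcal B_L$ be the family of orientation-preserving $L$-bi-Lipschitz maps of $\C$, and let $\mathcal G_M$ be the family of shears
\[
 x+iy\longmapsto x+i(y+a(x)),\qquad a:\R\to\R\ \text{ $M$-Lipschitz}.
\]
The images of $\R$ under these maps form our three classes of curves. We have $\mathcal B_L\subset\mathcal Q_{L^2}$, and $\mathcal G_M\subset\mathcal B_L$ when $L^2+L^{-2}=2+M^2$. Each family is invariant under $f\mapsto f(\cdot+b)-f(b)$, $b\in\R$.

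Let $\mathcal F$ be one of these families. A \emph{ray} of $\mathcal F$ is a set $\gamma=f([0,\infty))$ with $f\in\mathcal F$ and $f(0)=0$. For $r<R$, let $\ell_\gamma(r,R)$ be the extremal length of the family of curves in $\{r\le|z|\le R\}\setminus\gamma$ that join the two circles. The \emph{tip exponent} of $\mathcal F$ is
\begin{equation}\label{eq:beta}
 \beta(\mathcal F)=\limsup_{T\to\infty}\ \frac\pi T\sup_{\gamma,\,r}\ell_\gamma(r,e^Tr),
 \qquad\text{and we set}\quad\sigma(M)=\beta(\mathcal G_M).
\end{equation}
Lemma~\ref{lem:length-area} below shows in particular that it is finite.

Given a ray, let $\psi$ map $\C\setminus\gamma$ conformally onto the upper half-plane. Then $g(w)=\psi(f(w^2))$ is a quasiconformal self-map of the upper half-plane, with the same dilatation as $f$, and it extends to the sphere by reflection. We normalize $\psi$ so that $g$ fixes $0$, $1$ and $\infty$. Put $\psi^*(r)=\sup_{|z|\le r}|\psi(z)|$. Applying \eqref{eq:qs} to $f^{-1}$ and $g$, and using $g(\R)=\R$, we find
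\begin{equation}\label{eq:psi}
 |\psi(z)|\approx\psi^*(|z|)\approx\psi^*(2|z|),\qquad
 \Im\psi(f(-t))\approx|\psi(f(-t))|\quad(t>0).
\end{equation}
Here and in the next lemma the constants depend only on $\mathcal F$.

\begin{lemma}\label{lem:ell}
For every ray and all $r<R$,
\[
 \left|\pi\ell_\gamma(r,R)-\log\frac{\psi^*(R)}{\psi^*(r)}\right|\le C.
\]
\end{lemma}

\begin{proof}
The function $\log\psi$ maps $\C\setminus\gamma$ onto a horizontal strip of height $\pi$. Put $a=\log\psi^*(r)$ and $b=\log\psi^*(R)$. By \eqref{eq:psi}, the image of each curve of the family runs from $\{\Re\le a\}$ to $\{\Re\ge b-C\}$. Conversely, the preimage of each horizontal segment from $\{\Re=a-C\}$ to $\{\Re=b+1\}$ contains a curve of the family. Compare with the extremal lengths of the two rectangles.
\end{proof}

\subsection{Dimension drop at and above the tip exponent}

\begin{proposition}\label{prop:drop}
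Let $f\in\mathcal F$ and let $E\subset f(\R)$ be $s$-regular, with $\beta(\mathcal F)\le s<1$. Then $\dim\omega<s$.
\end{proposition}

\begin{proof}
Choose $K$ with $\mathcal F\subset\mathcal Q_K$, and put $F=f^{-1}(E)\subset\R$. Constants may depend on $E$ and $\mathcal F$.

\smallskip
\noindent\emph{Step 1: finding a tip.}
Let $J$ be an interval and $d=\diam f(J)$. If $f(J)$ lies in the $\varepsilon d$-neighborhood of $E$, regularity allows us to cover it by $C\varepsilon^{-s}$ disks of radius $2\varepsilon d$. Since $f(J)$ is connected and $s<1$, this is impossible for small $\varepsilon$. By quasisymmetry,
\begin{equation}\label{eq:porous}
 \text{every interval $J$ contains a point at distance at least $c|J|$ from $F$.}
\end{equation}

Fix $x=f(\xi)\in E$ and $0<r\le\diam E$. Let $t_*$ be the largest radius with $f(B(\xi,t_*))\subset B(x,r)$. Apply \eqref{eq:porous} to $[\xi-t_*/2,\xi]$, and let $b$ be the first point of $F$ to the right of the point obtained. Then $y=f(b)\in E\cap B(x,r)$. Translate so that $b=y=0$. For some $t_0\approx t_*$,
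\[
 F\cap(-t_0,0)=\varnothing,\qquad |f(-t_0/2)|\approx r.
\]
Let $\psi$ and $g$ be associated with the ray $f([0,\infty))$, and put
\[
 U=G\circ f,\qquad V=\Im\psi\circ f,\qquad S_t=B(0,t)\setminus[0,\infty).
\]
For $t\le t_0/2$ we have $\dist(-t,F)=t$. Writing $\rho=|f(-t)|$, we deduce from Lemma~\ref{lem:corkscrew} and \eqref{eq:psi} that, as long as $\rho\le r$,
\begin{equation}\label{eq:UV}
 \frac{U(-t)}{V(-t)}\approx\frac{\omega(B(y,\rho))}{\psi^*(\rho)},\qquad
 \frac{U(-t_0/2)}{V(-t_0/2)}\approx\frac{\omega(B(x,r))}{\psi^*(r)}.
\end{equation}

\smallskip
\noindent\emph{Step 2: comparison with the slit.}
There is $\theta\in(0,1/2)$ such that, if $W\ge0$ on $S_t$ and $W\circ f^{-1}$ is harmonic in $f(S_t)$, then
\begin{equation}\label{eq:hopf}
 W\ge c\,\frac{W(-t/2)}{V(-t/2)}\,V\qquad\text{on }S_{\theta t}.
\end{equation}
Indeed, let $R=\dist(0,g(\partial B(0,\sqrt t/2)))$, so that $R\approx V(-t/2)$. The function $u=W\circ f^{-1}\circ\psi^{-1}$ is nonnegative and harmonic in the upper half of $B(0,R)$. The point $g^{-1}(iR/2)$ lies in $B(0,\sqrt t/2)$ at distance at least $c\sqrt t$ from $\R$, so Harnack's inequality gives $u(iR/2)\approx W(-t/2)$. By Hopf's lemma, $u(\zeta)\ge c\,u(iR/2)\Im\zeta/R$ for $|\zeta|<R/2$. Finally, $\psi(f(S_{\theta t}))\subset B(0,R/2)$ for small $\theta$.

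\smallskip
\noindent\emph{Step 3: the gain from the gaps.}
For $t\le t_0$, set $\mu(t)=\inf_{S_t}U/V$. We claim that
\begin{equation}\label{eq:gain}
 \mu(\theta t)\ge(1+c)\mu(t).
\end{equation}
By \eqref{eq:porous}, there is $\zeta\in[t/4,t/2]$ with $\dist(\zeta,F)\ge c_1t$. Harnack's inequality in $\C\setminus F$ gives
\[
 U\ge c_2U(-t/2)\ge c_2\mu(t)V(-t/2)\qquad\text{on }B(\zeta,c_1t/2).
\]
On the other hand, $g(\sqrt\zeta)$ is real, so \eqref{eq:qs} gives $V(\zeta+i\varepsilon t)\le C\varepsilon^{1/K}V(-t/2)$. For a small fixed $\varepsilon$, the nonnegative function $W=U-\mu(t)V$ on $S_t$ thus satisfies
\[
 W(\zeta+i\varepsilon t)\ge\tfrac12c_2\,\mu(t)V(-t/2).
\]
Harnack's inequality in $S_t$ yields $W(-t/2)\gtrsim\mu(t)V(-t/2)$, and \eqref{eq:hopf} proves \eqref{eq:gain}.

\smallskip
\noindent\emph{Step 4: conclusion.}
Apply \eqref{eq:hopf} to $U$ in $S_{t_0}$, and iterate \eqref{eq:gain}. We obtain $\eta>0$ such that
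\[
 \frac{U(-t)}{V(-t)}\gtrsim\left(\frac{t_0}{t}\right)^\eta\frac{U(-t_0/2)}{V(-t_0/2)},\qquad 0<t<\theta t_0.
\]
As $t$ varies, $\rho=|f(-t)|$ takes all values in $(0,cr]$, and $t_0/t\gtrsim(r/\rho)^{1/K}$. By Lemma~\ref{lem:ell} and \eqref{eq:beta}, $\psi^*(\rho)/\psi^*(r)\ge c_\varepsilon(\rho/r)^{\beta(\mathcal F)+\varepsilon}$ for every $\varepsilon>0$. Taking $\varepsilon=\eta/(2K)$ and using \eqref{eq:UV}, we get
\[
 \omega(B(y,\rho))\gtrsim(\rho/r)^{\beta(\mathcal F)-\eta/(2K)}\,\omega(B(x,r)).
\]
The exponent is smaller than $s$, so Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Quasicircles, bi-Lipschitz curves and spiral arcs}
\label{sec:spiral}

\subsection{The length--area estimate}

\begin{lemma}\label{lem:length-area}
We have
\[
 \beta(\mathcal Q_K)\le\frac{(K+K^{-1})^2}{8},\qquad
 \beta(\mathcal B_L)\le\frac{L^2+L^{-2}-1}{2}.
\]
\end{lemma}

\begin{proof}
Let $f\in\mathcal Q_K$ fix $0$, let $\gamma=f([0,\infty))$, and let $R=e^Tr$. Take the largest $t_1$ with $f(B(0,t_1))\subset B(0,r)$ and the smallest $t_2$ with $f(B(0,t_2))\supset B(0,R)$. Put $\mathcal A=\{t_1<|z|<t_2\}$ and $T'=\log(t_2/t_1)$. By quasisymmetry, $f(\mathcal A)\subset\{r/C<|z|<CR\}$.

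Use polar coordinates $z=te^{i\theta}$, write $J$ for the Jacobian of $f$, and set
\[
 a=\frac{|\partial_\theta f|^2}{t^2J},\qquad b=\frac{|\partial_tf|^2}{J}.
\]
The sum $a+b$ is the sum of the two ratios of the singular values of $Df$. Hence the averages $\bar a,\bar b$ over $\mathcal A$ with respect to $dA/t^2$, a measure of total mass $2\pi T'$, satisfy
\begin{equation}\label{eq:trace}
 \bar a+\bar b\le K+K^{-1}.
\end{equation}

The image of each circle $|z|=t$ surrounds the origin. By the Cauchy--Schwarz inequality,
\[
 (2\pi T')^2\le\left(\int_{\mathcal A}\frac{|\partial_\theta f|}{|f|}\frac{dA}{t^2}\right)^2
 \le2\pi T'\bar a\int_{\mathcal A}\frac{J}{|f|^2}\,dA
 \le(2\pi)^2T'\bar a\,(T+C).
\]
Thus
\begin{equation}\label{eq:circles}
 T'\le\bar a\,(T+C).
\end{equation}
The image of each radial segment of $\mathcal A$ with $0<\theta<2\pi$ contains a curve of the family defining $\ell_\gamma(r,R)$. If a metric $\varrho$ gives length at least one to all curves of that family, then
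\[
 (2\pi)^2\le\left(\int_{\mathcal A}\varrho(f)\,|\partial_tf|\,\frac{dA}{t}\right)^2\le2\pi T'\bar b\int\varrho^2\,dA.
\]
Therefore
\begin{equation}\label{eq:radii}
 \pi\ell_\gamma(r,R)\le\tfrac12\bar b\,T'.
\end{equation}

Combining \eqref{eq:trace}--\eqref{eq:radii}, we find
\[
 \pi\ell_\gamma(r,R)\le\tfrac12\bar a\bar b\,(T+C)\le\tfrac18(K+K^{-1})^2(T+C).
\]
If $f\in\mathcal B_L$, we may take $K=L^2$, and $T'=T+O(1)$. Now \eqref{eq:circles} gives $\bar a\ge1-O(1/T)$, so that $\bar b\le L^2+L^{-2}-1+O(1/T)$. The second bound follows from \eqref{eq:radii}.
\end{proof}

\subsection{The reference arcs}

\begin{lemma}\label{lem:arc}
Let $0<\alpha\le1$ and $\Gamma=\phi(I)\subset B(0,1)$, with $\phi$ quasiconformal. Denote by $d(z)$ the distance from $z$ to the endpoints of $\Gamma$. Assume the following.
\begin{enumerate}
\item[(i)] Near each endpoint, $\Gamma$ is similar to the initial part of a ray whose conformal map satisfies $|\psi(z)|\lesssim|z|^\alpha$ near $0$.
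\item[(ii)] Away from its endpoints $\Gamma$ is $C^2$, with curvature at most $C/d(\xi)$ at $\xi$.
\end{enumerate}
Then $\Gamma$ is an $\alpha$-arc.
\end{lemma}

\begin{proof}
Near an endpoint, $\psi$ transforms $G_\Gamma$ into a bounded harmonic function in a half-disk which vanishes on the diameter. By reflection and (i), $G_\Gamma(z)\lesssim d(z)^\alpha$ near the endpoints, and hence in all of $\C$.

Given $z$, let $\xi\in\Gamma$ be a nearest point and put $d=d(\xi)$. If $|z-\xi|\ge cd$, the preceding bound gives \eqref{eq:holder}. Otherwise, for $c$ small, (ii) shows that a subarc of $\Gamma$ crosses $B(\xi,2cd)$ as a graph with second derivative $O(1/d)$. The exterior disk barrier on either side of this graph gives
\[
 G_\Gamma(z)\lesssim\frac{|z-\xi|}{d}\sup_{B(\xi,2cd)}G_\Gamma\lesssim d^{\alpha-1}|z-\xi|\lesssim|z-\xi|^\alpha.\qedhere
\]
\end{proof}

For the rest of this section let $\mathcal F=\mathcal Q_K$ with $K>1$, or $\mathcal F=\mathcal B_L$ with $L>1$. Let $s_{\mathcal F}>1/2$ be the corresponding upper bound in Lemma~\ref{lem:length-area}. Denote by $\mathcal U$ the set of real $2\times2$ matrices with positive determinant whose singular values $\sigma_1\ge\sigma_2$ satisfy, respectively,
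\[
 \sigma_1<K\sigma_2\qquad\text{or}\qquad L^{-1}<\sigma_2\le\sigma_1<L.
\]
This set is open and connected and contains the identity. In the first case it is invariant under multiplication by positive scalars. A quasiconformal map of $\C$ whose differential lies in $\mathcal U$ almost everywhere belongs to $\mathcal F$.

Fix $\alpha\in[1/2,1]$ with $\alpha<s_{\mathcal F}$. Put $\kappa=\sqrt{2\alpha-1}$ and
\[
 \tau=\frac{1+i\kappa}{|1+i\kappa|}\quad\text{if }\mathcal F=\mathcal Q_K,\qquad
 \tau=1+i\kappa\quad\text{if }\mathcal F=\mathcal B_L.
\]
Choose a smooth function $h$ on $\R$ with $0\le h'\le1$, $h=0$ on $[-2,\infty)$ and $h'=1$ on $(-\infty,-3]$. Define
\[
 S(z)=z\exp\bigl((\tau-1)h(\log|z|)\bigr),\qquad S(0)=0.
\]
Since $|S(z)|$ is a strictly increasing function of $|z|$, the map $S$ is a homeomorphism. Up to rotations on both sides, $|z/S(z)|\,DS(z)$ is the matrix with columns $\tau'$ and $i$, where $\tau'=1+(\tau-1)h'(\log|z|)$ lies on the segment $[1,\tau]$. Its singular values satisfy
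\[
 \sigma_1\sigma_2=\Re\tau',\qquad \sigma_1^2+\sigma_2^2=1+|\tau'|^2.
\]
In the first case, the inequality $1+|\tau'|^2<(K+K^{-1})\Re\tau'$ defines a disk. This disk contains $1$, and it contains $\tau$ because $2/\Re\tau=\sqrt{8\alpha}$. In the second case, $|S(z)|=|z|$, $\sigma_1\sigma_2=1$, and $\sigma_1^2+\sigma_2^2\le1+2\alpha<L^2+L^{-2}$. In both cases,
\begin{equation}\label{eq:compact}
 |z/S(z)|\,DS(z)\ \text{ stays in a compact subset of }\mathcal U.
\end{equation}

Let $\phi(z)=\pm\frac12+S(z\mp\frac12)$ in $B(\pm\frac12,\frac14)$, and $\phi(z)=z$ elsewhere. Then $\phi\in\mathcal F$. Near its endpoints, $\Gamma=\phi(I)$ is similar to the spiral $\{e^{\tau t}:t\in\R\}\cup\{0\}$. The complement of this spiral consists of the points $z=e^{\tau t+i\theta}$ with $0<\theta<2\pi$, and
\[
 \tfrac12(1-i\kappa)(\tau t+i\theta)=\alpha\log|z|+\tfrac12\kappa\theta+\tfrac i2\theta.
\]
Thus $z^{(1-i\kappa)/2}$ maps the complement conformally onto the upper half-plane, and its modulus is comparable to $|z|^\alpha$. Condition (ii) of Lemma~\ref{lem:arc} holds by the self-similarity of the spiral. Hence $\Gamma$ is an $\alpha$-arc.

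\subsection{Passing a curve through the limiting set}

We want to insert small copies of $\phi$ at the nodes without accumulating distortion. For this we first make $\phi$ a homothety near each node.

\begin{lemma}\label{lem:straighten}
Let $\mathcal C\subset\mathcal U$ be compact and let $C_0>0$. There is $c>0$ with the following property. Suppose that $u\in C^2(B(0,1),\C)$ satisfies $u(0)=0$, $Du\in\mathcal C$ and $|D^2u|\le C_0$. Then there is a Lipschitz map $\tilde u$, with $D\tilde u\in\mathcal U$ almost everywhere, which equals $u$ outside $B(0,1/2)$ and is the identity on $B(0,c)$.
\end{lemma}

\begin{proof}
Let $A=Du(0)$ and let $\varepsilon$ be small. Using a cutoff at scale $\varepsilon$, modify $u$ inside $B(0,\varepsilon)$ so that it equals $z\mapsto Az$ on $B(0,\varepsilon/2)$. In $B(0,\varepsilon)$ the new differential is $A+O(\varepsilon)$.

Since $\mathcal U$ is open and connected and $\mathcal C$ is compact, there is a path $A(t)$, $t\in\R$, equal to $A$ for $t\le0$ and to the identity for $t\ge1$, which is $C$-Lipschitz and stays in a compact subset of $\mathcal U$. Both $C$ and this subset can be chosen independently of $A\in\mathcal C$. On $B(0,\varepsilon/2)$, put
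\[
 \tilde u(z)=A\Bigl(\varepsilon\log\frac{\varepsilon}{2|z|}\Bigr)z.
\]
Its differential is within $O(\varepsilon)$ of the path. Fix $\varepsilon$ small enough and take $c=\frac\varepsilon2e^{-1/\varepsilon}$.
\end{proof}

\begin{proposition}\label{prop:spiral}
If $0<s<\min(1,s_{\mathcal F})$, there are $f\in\mathcal F$ and an $s$-regular set $E\subset f(\R)$ with $\omega\approx\Hs|_E$.
\end{proposition}

\begin{proof}
Choose $\alpha>s$ in the preceding subsection, and apply Proposition~\ref{prop:construction} to $\Gamma$. It remains to find $f$ when $\delta$ is small.

\smallskip
\noindent\emph{Step 1: straightening at the nodes.}
Let $d_j=\dist(t_j,\{\pm\frac12\})$ and $a_j=|S(d_j)|/d_j$. Note that $a_j=1$ if $\mathcal F=\mathcal B_L$. The number $a_jd_j$ is the distance from $z_j$ to an endpoint of $\Gamma$, so $a_jd_j\ge\delta$. On $B(t_j,d_j/4)$ we have $|D^2\phi|\lesssim a_j/d_j$, and by \eqref{eq:compact} the matrix $a_j^{-1}D\phi$ stays in a fixed compact subset of $\mathcal U$.

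Put $e_j=c_0\delta/a_j\le c_0d_j$. For a small constant $c_0$, the disks $B(t_j,e_j)$ are disjoint, since their images lie in the disks $B(z_j,\delta/2)$. Apply Lemma~\ref{lem:straighten} to
\[
 u_j(w)=\frac{\phi(t_j+e_jw)-z_j}{c_0\delta},
\]
and modify $\phi$ accordingly in these disks. The resulting map $\tilde\phi$ satisfies $D\tilde\phi\in\mathcal U$ almost everywhere, and hence is quasiregular. It is the identity outside $B(0,1)$, so Stoilow's factorization shows that it is a homeomorphism. Moreover,
\[
 \tilde\phi(z)=z_j+a_j(z-t_j)\qquad\text{for }a_j|z-t_j|<c_1\delta,
\]
where $c_1$ does not depend on $\delta$. Take $\delta$ so small that $\delta^p<c_1\delta$.

\smallskip
\noindent\emph{Step 2: induction in the generations.}
By Lemma~\ref{lem:geometry}, the disks $B_Q=B(x_Q,r_Q)$ of generation $k$ are disjoint. Let
\[
 g_k(z)=x_Q+r_Q\tilde\phi\Bigl(\frac{z-x_Q}{r_Q}\Bigr)\quad\text{on these disks},\qquad g_k(z)=z\quad\text{elsewhere}.
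\]
Define $f_0(z)=z$ and $f_{k+1}=g_k\circ f_k$. We claim that $Df_k\in\mathcal U$ almost everywhere, and that for each $Q$ of generation $k$ there is a disk centered on $\R$ on which $f_k$ is a map $z\mapsto az+b$ onto $B_Q$. Here $a>0$, and $a=1$ if $\mathcal F=\mathcal B_L$.

Assume this for $k$. On each of those disks $Df_{k+1}$ is $a$ times a value of $D\tilde\phi$, and elsewhere $Df_{k+1}=Df_k$. This proves the first assertion for $k+1$. Since $\lambda_{Qj}<c_1\delta$, the map $g_k$ sends a disk centered at $x_Q+r_Qt_j$ onto $B_{Qj}$ by a homothety of ratio $a_j$. As $f_k^{-1}(x_Q+r_Qt_j)$ is real, the second assertion follows too.

Thus $f_k\in\mathcal F$ and $|f_{k+1}-f_k|\le2\delta^{pk}$. The uniform limit $f$ is the identity outside $B(0,1)$, and so it belongs to $\mathcal F$. All centers of generation $k$ lie on $f_k([-1,1])$, whence $E\subset f([-1,1])$.
\end{proof}

\section{Lipschitz graphs in the plane}
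\label{sec:graph}

\subsection{The size of the tip exponent}

\begin{lemma}\label{lem:sigma}
The number $\sigma(M)=\beta(\mathcal G_M)$ satisfies \eqref{eq:sigma}.
\end{lemma}

\begin{proof}
The bound $(1+M^2)/2$ follows from Lemma~\ref{lem:length-area} and the inclusion $\mathcal G_M\subset\mathcal B_L$. Every ray of $\mathcal G_M$ misses a sector of opening $2\pi-2\arctan M$, and the radial segments in this sector give the other upper bound.

For the lower bounds, suppose that $\gamma$ is a ray of $\mathcal G_M$ and $v$ is locally Lipschitz in $\C\setminus\gamma$, with
\[
 v(z)=\log|z|+O(1),\qquad \int_{e^{-T}<|z|<1}|\nabla v|^2\,dA\le DT+O(1).
\]
Using the pointwise Lipschitz constant of $v$ as a metric, we get $\ell_\gamma(e^{-T},1)\ge T/D-O(1)$. Hence $\sigma(M)\ge\pi/D$.

\smallskip
\noindent\emph{A sine curve.}
Let $b=\frac12\arctan M$ and $\gamma=\{e^{t+ib\sin t}:t\in\R\}\cup\{0\}$. The tangent makes an angle at most $2b$ with the real axis, so $\gamma$ is a ray of $\mathcal G_M$. Write the points of its complement as $e^{t+i\theta}$, with $\theta=b\sin t+\pi+u$ and $|u|<\pi$. Take $v=t+\frac b5u\cos t$. In the coordinates $(t,\theta)$,
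\[
 \partial_tv=1-\frac{b^2}{5}\cos^2t-\frac b5u\sin t,\qquad \partial_\theta v=\frac b5\cos t.
\]
The mean of $(\partial_tv)^2+(\partial_\theta v)^2$ over one period is
\[
 1-\frac{b^2}{5}+\frac{b^2}{25}\left(\frac{3b^2}{8}+\frac{\pi^2}{6}+\frac12\right)\le1-\frac{b^2}{10},
\]
because $b\le\pi/4$. So $D=2\pi(1-b^2/10)$ is allowed, and $\sigma(M)\ge\frac12+\frac{b^2}{20}$.

\smallskip
\noindent\emph{A zigzag.}
Let $P=M/3$, and let $\gamma$ be the polygonal ray with vertices $2^k(1+i(-1)^kP)$, $k\in\mathbb Z$. Its slopes are $\pm M$. For $x>0$, put $h_+(x)=P2^k$, where $k$ is the largest even integer with $2^k\le x$. Define $h_-(x)$ in the same way with odd $k$. For $z=x+iy\notin\gamma$, set
\[
 v(z)=\begin{cases}
 \log|z|,&x\le0,\\
 \log\max(y,h_+(x)),&x>0,\ z\text{ above }\gamma,\\
 \log\max(-y,h_-(x)),&x>0,\ z\text{ below }\gamma.
 \end{cases}
\]
At a jump of $h_+$, the points above $\gamma$ satisfy $y>h_+(x)$, and similarly for $h_-$. Thus $v$ is locally Lipschitz. Since $Px/4<h_\pm(x)\le Px$ and $|y|\le Px$ on $\gamma$, the function $v-\log|z|$ is bounded. In the right half-plane, $|\nabla v|\le1/|y|$ when $x<4|y|/P$, and $\nabla v=0$ almost everywhere else. We may therefore take $D=\pi+8/P$, which gives $\sigma(M)\ge M/(M+24/\pi)\ge M/(M+8)$.
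\end{proof}

\subsection{Examples below the tip exponent}

We do not know the extremal rays of $\mathcal G_M$, so we build a reference arc by repeating a long piece of an almost extremal one. For each $\varepsilon>0$ there are $\Lambda>1$ and a smooth function $\chi:[0,\infty)\to[0,1]$ with
\begin{equation}\label{eq:cutoff}
 \chi=0\ \text{ on }[0,1/\Lambda],\qquad \chi=1\ \text{ on }[1,\infty),\qquad |x\chi'(x)|\le\varepsilon.
\end{equation}
If $a(0)=0$, multiplying $a$ by a dilate of $\chi$ or of $1-\chi$ increases its Lipschitz constant by a factor at most $1+\varepsilon$.

\begin{proposition}\label{prop:graph}
If $0<s<\sigma(M)$, Proposition~\ref{prop:construction} can be applied to a suitable arc so that the resulting set $E$ lies on an $M$-Lipschitz graph.
\end{proposition}

\begin{proof}
Fix $s<\alpha<\alpha'<\sigma(M)<1$, and $0<\varepsilon<1/2$ with $(1-\varepsilon)\alpha'>\alpha$. We write $\ell_a$ for $\ell_\gamma$ when $\gamma$ is the graph of $a$ over $[0,\infty)$.

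\smallskip
\noindent\emph{Step 1: a smooth block.}
By \eqref{eq:beta} and scaling, for arbitrarily large $T$ there is an $M$-Lipschitz function $a$ with $a(0)=0$ and $\pi\ell_a(e^{-T},1)\ge\alpha'T$. Put $r=e^{-T}/2$. The map $x+iy\mapsto x+i(1-\varepsilon)y$ has dilatation $(1-\varepsilon)^{-1}$ and multiplies moduli of points by a factor in $[1/2,1]$. Therefore
\[
 \pi\ell_{(1-\varepsilon)a}(r,1)\ge(1-\varepsilon)\alpha'T.
\]

Approximate $(1-\varepsilon)a$ uniformly by smooth $(1-\varepsilon)M$-Lipschitz functions $a_k$ vanishing at $0$. The associated shears converge uniformly, and the normalized maps $g_k$ of Section~\ref{sec:tip} form a compact family. Along a subsequence, the conformal maps $\psi_k$ thus converge to the conformal map of the limiting ray. By \eqref{eq:psi} and Lemma~\ref{lem:ell}, $\pi\ell_{a_k}(r,1)=\log|\psi_k(-1)/\psi_k(-r)|+O(1)$, and the same holds in the limit. Hence, for some $k$,
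\begin{equation}\label{eq:block}
 \pi\ell_{a_k}(r,1)\ge(1-\varepsilon)\alpha'T-C(M).
\end{equation}

Let $r'=r/\sqrt{1+M^2}$ and $b_0(x)=\chi(x/r')(1-\chi(x/\Lambda))a_k(x)$, extended by zero to $x<0$. This function is smooth, $(1-\varepsilon^2)M$-Lipschitz, and supported in $[r'/\Lambda,\Lambda]$. Its graph contains the part of the ray of $a_k$ that lies in $\{r\le|z|\le1\}$. So \eqref{eq:block} holds for $b_0$ as well.

\smallskip
\noindent\emph{Step 2: the reference arc.}
Put $\vartheta=r'/(2\Lambda^2)$ and
\[
 b(x)=\sum_{k\ge1}\vartheta^kb_0(\vartheta^{-k}x).
\]
The terms have disjoint supports. Since $\log(1/\vartheta)=T+O_{M,\varepsilon}(1)$, we can fix $T$ so large that $\pi\ell_{b_0}(r,1)\ge\alpha\log(1/\vartheta)$, that $\supp b\subset[0,1/4]$, and that $|b|\le1/4$. The serial rule for extremal length gives
\[
 \pi\ell_b(\vartheta^{k+1},\vartheta)\ge k\alpha\log(1/\vartheta).
\]
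By Lemma~\ref{lem:ell}, the conformal map of this ray is $O(|z|^\alpha)$ at the origin. Also $|b''(x)|\lesssim1/x$ for $x>0$. Lemma~\ref{lem:arc} now shows that the graph $\Gamma$ over $I$ of
\[
 A(x)=b(\tfrac12+x)+b(\tfrac12-x)
\]
is an $\alpha$-arc. Apply Proposition~\ref{prop:construction} to it.

\smallskip
\noindent\emph{Step 3: the limiting graph.}
The nodes are $z_j=t_j+iA(t_j)$. With $c=(1+M^2)^{-1/2}$, the points $t_j$ and $\pm1/2$ are $c\delta$-separated. Take a cutoff $\chi_1$ as in \eqref{eq:cutoff}, with $\varepsilon^2$ in place of $\varepsilon$. Put
\[
 \tilde A(x)=A(t_j)+\chi_1\Bigl(\frac{2|x-t_j|}{c\delta}\Bigr)\bigl(A(x)-A(t_j)\bigr)\qquad\text{for }|x-t_j|<c\delta/2,
\]
and $\tilde A=A$ elsewhere. Then $\tilde A$ is $M$-Lipschitz and supported in $I$. It equals $\Im z_j$ for $|x-t_j|\le c_1\delta$, where $c_1$ does not depend on $\delta$. Assume that $\delta^p<c_1\delta$, and consider
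\[
 A_\infty(x)=\sum_Qr_Q\,\tilde A\Bigl(\frac{x-\Re x_Q}{r_Q}\Bigr).
\]
Each term is constant on the interval $\Re x_P+r_PI$ of each of its proper descendants $P$, and two terms have disjoint supports if neither word extends the other. Hence the series converges uniformly to an $M$-Lipschitz function. For each $Q$ of generation $k$, the sum over generations less than $k$ takes the value $\Im x_Q$ at $\Re x_Q$. Letting $k\to\infty$, we see that $E$ lies on the graph of $A_\infty$.
\end{proof}

\section{Higher dimensions and the main theorems}
\label{sec:higher}

Let $n\ge2$, and write points of $\R^{n+1}$ as $X=(x,x_{n+1})$.

\subsection{Rotation of the planar examples}

Surfaces of revolution were used for this purpose in~\cite[Section~4]{DJJ}. In our setting the planar set can be rotated without further adjustment.

\begin{lemma}\label{lem:rotation}
Let $E$ be a set of dimension $s_0$ given by Proposition~\ref{prop:construction}, translated so that $x_\varnothing=4$. Then
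\[
 \widetilde E=\{(x,x_{n+1}):|x|+ix_{n+1}\in E\}
\]
is $s$-regular with $s=n-1+s_0$, and $\omega_{\widetilde E}\approx\Hs|_{\widetilde E}$.
\end{lemma}

\begin{proof}
The set $\widetilde E$ is bi-Lipschitz equivalent to $E\times\mathbb S^{n-1}$, so it is $s$-regular. Its Green function has the form $w(|x|+ix_{n+1})$. The function $v(z)=(\Re z)^{(n-1)/2}w(z)$ vanishes on $E$ and satisfies
\[
 \Delta v=\frac{(n-1)(n-3)}{4(\Re z)^2}\,v\qquad\text{off }E.
\]

For $Q\ne\varnothing$, let $D_Q=B(x_Q,4r_Q)$, and let $a_Q$ and $b_Q$ be the minimum and maximum of $v/G_E$ on $\partial D_Q$. By Lemma~\ref{lem:corkscrew}, $G_E\approx r_Q^{s_0}$ on $\partial D_Q$, and hence also on each $\partial D_{Qj}$. The maximum principle and Harnack's inequality in $\R^{n+1}$ give $\sup_{D_Q}v\lesssim a_Qr_Q^{s_0}$.

Let $h$ be the harmonic function in $D_Q\setminus E$ with boundary values $v$. Then $a_QG_E\le h\le b_QG_E$. Comparing $v-h$ with a multiple of $16r_Q^2-|z-x_Q|^2$, we find $|v-h|\lesssim a_Qr_Q^{2+s_0}$. Consequently,
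\[
 a_{Qj}\ge(1-Cr_Q^2)a_Q,\qquad b_{Qj}\le(1+Cr_Q^2)b_Q.
\]
Iterate from a generation in which $Cr_Q^2\le1/2$. Since $r_Q$ decays geometrically, we get $w\approx v\approx r_Q^{s_0}$ on $\partial D_Q$, uniformly in $Q$. Lemma~\ref{lem:corkscrew}, applied to $\widetilde E$, now gives $\omega_{\widetilde E}(B(X,r))\approx r^{n-1+s_0}$ for $X\in\widetilde E$ and $0<r\le\diam\widetilde E$.
\end{proof}

\subsection{A growth estimate in cones}

We replace the length--area method by Picone's identity. The terms that are linear in the slope will cancel by reflection.

\begin{lemma}\label{lem:picone}
Let $E$ be $s$-regular, with $n-1<s<n$ and $0\in E$. Let $f(X)=(x,x_{n+1}+a(x))$, where $a$ is $M_0$-Lipschitz and $a(0)=0$. Let $\Theta$ be a smooth function on $\mathbb S^n$, even in $x_{n+1}$, with $\int\Theta^2=1$, and put
\[
 \nu^2=\int_{\mathbb S^n}|\nabla\Theta|^2+\frac{(n-1)^2}{4},\qquad s'=\frac{n-1}{2}+(1+M_0^2)\nu.
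\]
Suppose that $r_0\le\diam E$, and that $\dist(f(X),E)\ge c|X|$ whenever $X/|X|\in\supp\Theta$ and $|X|\le2r_0$. Then
\[
 \omega(B(0,\rho))\gtrsim(\rho/r_0)^{s'}\omega(B(0,r_0)),\qquad 0<\rho<r_0,
\]
with a constant depending only on $M_0$, $\Theta$, $c$ and the constants in Lemma~\ref{lem:corkscrew}.
\end{lemma}

\begin{proof}
Since $\Delta\log G=-|\nabla\log G|^2$, integration by parts gives
\begin{equation}\label{eq:picone}
 \int|\eta\nabla\log G-\nabla\eta|^2=\int|\nabla\eta|^2
\end{equation}
for every Lipschitz function $\eta$ with compact support disjoint from $E$. Put $T=\log(r_0/\rho)$ and $\mathcal A=\{\rho<|X|<r_0\}$. Take $\eta=\varphi\circ f^{-1}$, where
\[
 \varphi(X)=\chi(|X|)\,|X|^{(1-n)/2}\,\Theta(X/|X|),
\]
and $\chi$ equals $1$ on $[\rho,r_0]$, is supported in $[\rho/2,2r_0]$, and satisfies $|t\chi'(t)|\lesssim1$.

The map $f$ preserves volume, and
\[
 |\nabla\eta|^2\circ f=|\nabla\varphi|^2-2(\nabla a\cdot\nabla_x\varphi)\,\partial_{n+1}\varphi+|\nabla a|^2(\partial_{n+1}\varphi)^2.
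\]
The middle term is odd in $x_{n+1}$. Hence
\begin{equation}\label{eq:energy}
 \int|\nabla\eta|^2\le(1+M_0^2)\int|\nabla\varphi|^2\le(1+M_0^2)\nu^2T+C.
\end{equation}
Let $\partial_t$ denote the radial derivative. In
\[
 |X|^2|\partial_tf|^2=|X|^2+2x_{n+1}(\nabla a\cdot x)+(\nabla a\cdot x)^2
\]
the middle term is again odd, so
\begin{equation}\label{eq:flux}
 \int_{\mathcal A}\frac{\varphi^2}{|X|^2}|\partial_tf|^2\le(1+M_0^2)T.
\end{equation}

Now consider
\[
 \mathcal I=\int_{\mathcal A}\frac{\varphi}{|X|}\,\partial_tf\cdot\bigl[(\eta\nabla\log G-\nabla\eta)\circ f\bigr]
 =\int_{\mathcal A}\frac{\varphi}{|X|}\bigl(\varphi\,\partial_t\log(G\circ f)-\partial_t\varphi\bigr).
\]
By \eqref{eq:picone}--\eqref{eq:flux} and the Cauchy--Schwarz inequality, $\mathcal I\le(1+M_0^2)\nu T+C$. On the other hand, polar coordinates and Lemma~\ref{lem:corkscrew} give
\[
 \mathcal I=\int_{\mathbb S^n}\Theta(\theta)^2\log\frac{G(f(r_0\theta))}{G(f(\rho\theta))}\,d\theta+\frac{n-1}{2}T
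 =\log\frac{\omega(B(0,r_0))}{\omega(B(0,\rho))}-\frac{n-1}{2}T+O(1).
\]
The lemma follows.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Dimension drop at and above each threshold follows from Lemma~\ref{lem:length-area} and Proposition~\ref{prop:drop}. For $K,L>1$, the examples are those of Proposition~\ref{prop:spiral}. For $K=1$ or $L=1$, apply Proposition~\ref{prop:construction} to the $\frac12$-arc $I$. The resulting sets lie in $\R$, and this recovers the theorem of~\cite{CJTa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Combine Proposition~\ref{prop:drop}, Lemma~\ref{lem:sigma} and Proposition~\ref{prop:graph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Part (a) follows from Proposition~\ref{prop:graph} and Lemma~\ref{lem:rotation}, since $\widetilde E$ lies on the graph of the $M$-Lipschitz function $x\mapsto A_\infty(|x|-4)$.

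For (b), let $E$ lie on the graph of an $M$-Lipschitz function $a$, and let $F\subset\R^n$ be its projection. The set $F$ is $s$-regular with $s<n$, so every ball of radius $r$ in $\R^n$ contains a point at distance at least $cr$ from $F$. Fix $X_0\in E$ and $0<r\le\diam E$. Choose such a point within $r/(4\sqrt{1+M^2})$ of the projection of $X_0$, and take a point of $F$ nearest to it. The corresponding point of $E$ belongs to $B(X_0,r)$. After a translation and a horizontal rotation, we may assume that it is the origin and that $F\cap B(-te_1,t)=\varnothing$, with $t\approx r$. Thus
\begin{equation}\label{eq:touch}
 x_1\ge-\frac{|x|^2}{2t}\qquad\text{for all }x\in F.
\end{equation}
We apply Lemma~\ref{lem:picone} in two ways.

First let $\Pi=\{x_1\ge0,\ x_{n+1}=0\}$. The function $\Im\sqrt{x_1+ix_{n+1}}$ is positive and harmonic off $\Pi$, vanishes on $\Pi$, and is homogeneous of degree $1/2$. The first Dirichlet eigenvalue of $\mathbb S^n\setminus\Pi$ is therefore $\frac12(n-\frac12)$. Approximating the eigenfunction, we obtain even functions $\Theta$, supported away from $\Pi$, with $\nu$ as close to $n/2$ as we wish. Let $f$ be the shear defined by $a$. By \eqref{eq:touch}, each $X\in f^{-1}(E)$ is within $|X|^2/(2t)$ of $\Pi$. So the lemma applies with $M_0=M$ and $r_0\approx_\Theta r$, and $s'$ can be taken arbitrarily close to
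\[
 \frac{n-1}{2}+(1+M^2)\frac n2=n-\frac12+\frac n2M^2.
\]

Next let $\Pi_M=\{x_1\ge0,\ |x_{n+1}|\le M|x|\}$. The domain $\mathbb S^n\setminus\Pi_M$ is symmetric in $x_{n+1}$ and contains an open hemisphere together with neighborhoods of two points of its boundary. Its first eigenvalue is thus less than $n$. We can therefore choose an even $\Theta$, supported away from $\Pi_M$ and depending only on $n$ and $M$, with $\nu<(n+1)/2$. By \eqref{eq:touch}, each $X\in E$ is within $|X|^2/t$ of $\Pi_M$, as one sees by replacing $x_1$ with $|x_1|$. The lemma applies with $f$ the identity, $M_0=0$ and $r_0\approx r$. It gives $s'=n-\varepsilon(n,M)<n$.

In both cases $\omega(B(0,r_0))\approx\omega(B(X_0,r))$ by doubling. Under the hypothesis of (b), one of the two choices gives $s'<s$, with constants independent of $X_0$ and $r$. Lemma~\ref{lem:criterion} shows that $\dim\omega<s$.
\end{proof}

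\begin{thebibliography}{99}

\bibitem{AH} H. Aikawa and K. Hirata, \emph{Doubling conditions for harmonic measure in John domains}, Ann. Inst. Fourier \textbf{58} (2008), 429--445.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause and E. Saksman, \emph{Bilipschitz and quasiconformal rotation, stretching and multifractal spectra}, Publ. Math. IH\'ES \textbf{121} (2015), 113--154.

\bibitem{Az} J. Azzam, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, Potential Anal. \textbf{53} (2020), 1025--1041.

\bibitem{Bat} A. Batakis, \emph{Harmonic measure of some Cantor type sets}, Ann. Acad. Sci. Fenn. Math. \textbf{21} (1996), 255--270.

\bibitem{Bou} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. \textbf{87} (1987), 477--483.

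\bibitem{CJTa} Y. Cai, C. Jeznach and X. Tolsa, \emph{Failure of dimension drop for harmonic measure on Ahlfors regular flat boundaries}, arXiv:2610.15805.

\bibitem{CJTb} Y. Cai, C. Jeznach and X. Tolsa, \emph{Failure of dimension drop for harmonic measure on Ahlfors regular boundaries of dimension close to $1$}, arXiv:2610.15759.

\bibitem{CT} Y. Cai and X. Tolsa, \emph{Dimension drop for harmonic measure on Ahlfors regular boundaries}, arXiv:2604.21047.

\bibitem{Car} L. Carleson, \emph{On the support of harmonic measure for sets of Cantor type}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 113--123.

\bibitem{DFM} G. David, J. Feneuil and S. Mayboroda, \emph{Elliptic theory for sets with higher co-dimensional boundaries}, Mem. Amer. Math. Soc. \textbf{274} (2021).

\bibitem{DJJ} G. David, C. Jeznach and A. Julia, \emph{Cantor sets with absolutely continuous harmonic measure}, J. \'Ec. polytech. Math. \textbf{10} (2023); arXiv:2303.02055.

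\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{GuM} V. Gutlyanski\u{\i} and O. Martio, \emph{Rotation estimates and spirals}, Conform. Geom. Dyn. \textbf{5} (2001), 6--20.

\bibitem{JW} P. W. Jones and T. H. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. \textbf{161} (1988), 131--144.

\bibitem{Pa} A. Pathak, \emph{On the dimension drop for harmonic measure on uniformly non-flat Ahlfors--David regular boundaries}, arXiv:2601.16167.

\bibitem{Pr} I. Prause, \emph{Quasidisks and twisting of the Riemann map}, arXiv:1611.06734.

\bibitem{Ran} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{T} X. Tolsa, \emph{The dimension of harmonic measure on some AD-regular flat sets of fractional dimension}, Int. Math. Res. Not. (2024); arXiv:2301.04084.

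\bibitem{Vol} A. Volberg, \emph{One phase problem for two positive harmonic function: below the codimension $1$ threshold}, arXiv:2205.03687.

\bibitem{Wol} T. H. Wolff, \emph{Counterexamples with harmonic gradients in $\mathbb R^3$}, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton University Press, 1995, 321--384.

\end{thebibliography}

\end{document}
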